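\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb{R}}
\def\S{\mathbb{S}}
\newtheorem{teo}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Efimov's Theorem for Properly Immersed\\ Hypersurfaces of Any Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that no properly immersed hypersurface of $\R^{n+1}$ has Ricci curvature bounded above by a negative constant. This settles, for proper immersions of every dimension, the extension of Efimov's theorem conjectured by Reilly and Yau. Instead of properness it is enough to assume completeness and a bound for the mean curvature inside each ball of $\R^{n+1}$. For noncompact hypersurfaces of dimension $n\geq3$ the Ricci bound cannot hold even outside a compact set. We also extend to higher dimensions the description of negatively curved ends due to G\'alvez, Mart\'{\i}nez and Teruel, and Efimov's differential test for homeomorphism.
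\end{abstract}

\section{Introduction}

Efimov's theorem \cite{E,KM} says that the Gauss curvature of a complete surface in $\R^3$ cannot stay below a negative constant. G\'alvez, Mart\'{\i}nez and Teruel \cite{GMT} studied what happens when the bound is only required outside a compact set. They showed that the surface is then proper, that its total curvature and area are finite, and that each end is asymptotic to a half-line. A related result is due to Mendon\c{c}a \cite{Me}.

The corresponding problem in higher dimensions was raised by Reilly \cite{R} and Yau \cite{Y}:
\begin{quote}
{\sc Reilly--Yau Conjecture}. {\sl There is no complete hypersurface in $\R^{n+1}$ with ${\rm Ric}\leq {\rm const}<0$.}
\end{quote}
Smyth and Xavier \cite{SX} proved it for $n=3$, and for $n\geq4$ when the sectional curvature omits some real value. It also holds for entire graphs, see \cite{F}. The method of \cite{SX} works whenever one principal curvature has the sign opposite to all the others. The difficult case is that of at least two principal curvatures of each sign, where the hypothesis of \cite{SX} forces the mean curvature to be bounded (Remark \ref{rsx}).

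Here we allow any dimension, any distribution of signs and any growth of the curvature at infinity. Our main result is the following, see Theorem \ref{tric} and Corollary \ref{cproper}:
\begin{quote}
{\sl No properly immersed hypersurface of $\R^{n+1}$, $n\geq2$, satisfies ${\rm Ric}\leq{\rm const}<0$. If $n\geq3$, a properly immersed hypersurface which satisfies this inequality outside a compact set is compact.}
\end{quote}
The same holds for every complete hypersurface whose mean curvature is bounded inside each ball of $\R^{n+1}$. We do not obtain the conjecture in full: for $n\geq4$ it remains open for non proper immersions whose mean curvature blows up in a bounded region of space.

Most of the proof uses only that the principal curvatures $k_i$ do not vanish and that the negative products $k_ik_j$ stay away from zero. Under this weaker condition we obtain a counterpart of the theorem of \cite{GMT}, see Theorems \ref{tfinite} and \ref{tends}:
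\begin{quote}
{\sl Consider a properly immersed hypersurface of $\R^{n+1}$, $n\geq3$. Suppose that, outside a compact set, its principal curvatures are nonzero and take both signs, and that $k_ik_j\leq{\rm const}<0$ whenever $k_ik_j<0$. Then it has finite total Gauss--Kronecker curvature and finitely many ends, and every end is asymptotic to a half-line.}
\end{quote}

As in Efimov's work, the central point is the convexity of the Gauss image. His proof of it is two-dimensional. We place the Gauss map in a family of local diffeomorphisms parametrized by skew-symmetric matrices. In the total space of this family the obstruction to lifting segments is ruled by straight lines, and a maximum principle excludes it. The same argument gives a global inversion theorem (Theorem \ref{tinv}):
\begin{quote}
{\sl Let $f:\R^m\to\R^m$ be of class ${\cal C}^1$. If $Df(x)+S$ is invertible for all $x$ and all skew-symmetric $S$ in a fixed neighborhood of zero, then $f$ is injective and its image is convex.}
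\end{quote}
For $m=2$ this contains Efimov's differential test for homeomorphism \cite{E2}, in the case of a constant bound, and the injectivity theorem of Cobo, Gutierrez and Llibre \cite{CGL}. We refer to \cite{A} for a survey of such results.

\section{A test for global invertibility}

This section provides the tool on which the rest of the paper depends. It involves no curvature.

We denote by $\mathfrak{so}(m)$ the space of skew-symmetric $m\times m$ matrices, with the norm $|S|^2=\sum_{i<j}S_{ij}^2$, so that $|Sy|\leq|S||y|$. If $y\neq0$ and $w\perp y$, then
\begin{equation}\label{skew}
W=\frac{wy^T-yw^T}{|y|^2}\in\mathfrak{so}(m)\quad\text{satisfies}\quad Wy=w,\qquad |W|=\frac{|w|}{|y|},
\end{equation}
and $W$ vanishes on $\{w,y\}^\perp$.

We use freely the elementary properties of path lifting under a local diffeomorphism. A lift is determined by its initial point. If a path on $[0,1]$ lifts, then nearby paths lift from nearby initial points, and the lifts vary continuously.

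\begin{lem}\label{lmain}
Let $M$ be a Riemannian $m$-manifold and $f,g:M\to\R^m$ two ${\cal C}^1$-maps. Let $B\subset\R^m$ be an open ball of radius $r$, let $B'$ be the concentric closed ball of radius $9r$, and put
$$M_\Lambda=\{p\in M\ :\ f(p)\in B',\ |g(p)|\leq\Lambda\}.$$
Assume that, for every sufficiently large $\Lambda$,
\begin{itemize}
\item[(i)] every path $[0,1)\to M_\Lambda$ of finite length has a limit in $M$;
\item[(ii)] there is $\beta_\Lambda>0$ such that $|df(v)+S\,dg(v)|\geq\beta_\Lambda|v|$ for all $p\in M_\Lambda$, $v\in T_pM$ and $S\in\mathfrak{so}(m)$ with $|S|\leq 8r/\Lambda$.
\end{itemize}
Then $f$ maps each connected component of $f^{-1}(B)$ diffeomorphically onto a convex open set.
\end{lem}

\begin{proof}
The argument is in the spirit of the continuity principle of Hartogs. By (ii), $f$ is a local diffeomorphism on $f^{-1}(B)$. Fix $p\in f^{-1}(B)$, put $a=f(p)$, and let $D_p$ be the set of $z\in B$ such that the segment $[a,z]$ lifts from $p$. This set is open and star-shaped. The endpoints of the lifts form a connected open set $U_p$, which $f$ maps diffeomorphically onto $D_p$.

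It suffices to prove that every $D_p$ is convex. Indeed, $q\in U_p$ then implies $U_p\subset U_q$, hence $p\in U_q$ and $U_p=U_q$. So the sets $U_p$ are the components of $f^{-1}(B)$.

Suppose that $b_1,b_2\in D_p$ and $[b_1,b_2]\not\subset D_p$. Then $a,b_1,b_2$ are not collinear. After prolonging $[a,b_1]$ and $[a,b_2]$ slightly, some interior point of the triangle $ab_1b_2$ lies outside $D_p$. Parametrize the triangle by
$$z(x)=a+x_1\Big(\frac{b_1+b_2}{2}-a\Big)+x_2\,\frac{b_2-b_1}{2},\qquad x\in T=\{|x_2|\leq x_1\leq1\},$$
and note that $|dz(e)|\leq3r|e|$ for $e\in\R^2$. The set $Z=\{x\in T: z(x)\notin D_p\}$ is compact and $\tau=\min_Zx_1$ lies in $(0,1)$. Fix $0<\eta<\min\{\tau,1-\tau\}$. The compact set
$$T_0=\{x\in T\ :\ |x_2|=x_1\ \text{ or }\ x_1\leq\tau-\eta\}$$
is disjoint from $Z$.

Write $f_S=f+Sg$. The map $F(q,S)=(f_S(q),S)$ is a local diffeomorphism on the open set ${\cal R}\subset M\times\mathfrak{so}(m)$ where $df_S$ is invertible. For small $S$, let $p_S$ be the point near $p$ with $f_S(p_S)=a$. Take $\Lambda$ large and put $\sigma=8r/\Lambda$. We call a pair $(x,S)\in T\times\{|S|\leq\sigma\}$ {\sl good} if the path
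$$t\mapsto(z(tx),S),\qquad 0\leq t\leq1,$$
lifts to ${\cal R}$ from $(p_S,S)$, with $|g|<\Lambda$ along the lift. Otherwise we call it {\sl bad}. The bad pairs form a compact set containing $Z\times\{0\}$. Since $T_0$ is compact and $\sigma\to0$ as $\Lambda\to\infty$, we can fix $\Lambda$ so large that all pairs with $x\in T_0$ are good.

Let $(x^*,S^*)$ be a point where the function
$$Q(x,S)=\frac{\tau-x_1}{\eta}+\frac{|x|^2}{4}-\frac{3|S|^2}{2\sigma^2}$$
attains its maximum on the bad set. By the definition of $\tau$, this maximum is positive. At a bad pair the first term is less than $1$ and the second is at most $1/2$. Hence $|S^*|<\sigma$ and $x_1^*<\tau+\eta/2<1$. As $x^*\notin T_0$, the pair $(x^*,S^*)$ is interior to $T\times\{|S|\leq\sigma\}$.

For $0\leq t\leq1$ we have $\frac{d}{dt}Q(tx^*,S^*)\leq-x_1^*/\eta+(x_1^*)^2<0$. So $(tx^*,S^*)$ is good for all $t<1$, and the path of $(x^*,S^*)$ lifts on $[0,1)$ with $|g|<\Lambda$. Along the lift $|f-f_{S^*}|\leq\sigma\Lambda=8r$, so it lies in $M_\Lambda$. It has finite length by (ii), and by (i) it ends at a point $p^*\in M_\Lambda$. By (ii) again, $(p^*,S^*)\in{\cal R}$. Since the pair is bad, we must have
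$$|g(p^*)|=\Lambda.$$

Choose a unit vector $e\in\R^2$ such that $w=dz(e)$ is orthogonal to $g(p^*)$. By \eqref{skew} there is $W\in\mathfrak{so}(m)$ with $Wg(p^*)=w$ and $|W|\leq3r/\Lambda$. Then
$$F(p^*,S^*+tW)=\big(z(x^*+te),\,S^*+tW\big).$$
Lifts vary continuously and $F$ is injective near $(p^*,S^*)$. So, for small $|t|$, the lift associated with $(x^*+te,S^*+tW)$ ends at the same point $p^*$, and all these pairs are bad. But $Q(x^*+te,S^*+tW)$ is a quadratic polynomial in $t$ with leading coefficient
$$\frac14-\frac{3|W|^2}{2\sigma^2}\geq\frac14-\frac{27}{128}>0.$$
It has no local maximum at $t=0$, a contradiction.
\end{proof}

\begin{teo}\label{tinv}
Let $f:\R^m\to\R^m$ be a ${\cal C}^1$-map and $\epsilon>0$. If $\det(Df(x)+S)\neq0$ for all $x\in\R^m$ and all $S\in\mathfrak{so}(m)$ with $|S|\leq\epsilon$, then $f$ is a diffeomorphism onto a convex open set.
\end{teo}

\begin{proof}
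Take $g(x)=x$. The sets $M_\Lambda$ are compact, so Lemma \ref{lmain} applies to every ball $B$. Any two points of $\R^m$ lie in the same component of $f^{-1}(B)$ when $B$ is large enough.
\end{proof}

\begin{remark}
Let $m=2$ and let $J$ be the rotation by $\pi/2$. Then
$$\det(Df+sJ)=\det Df+s\,{\rm curl}f+s^2.$$
This is negative for $|s|<a$ under Efimov's condition $-\det Df\geq a|{\rm curl}f|+a^2$, where $a>0$ is a constant. The hypothesis of Theorem \ref{tinv} also says that $D(Jf)$ has no eigenvalue in $[-\epsilon,\epsilon]$, which is the condition of \cite{CGL}.
\end{remark}

For Gauss maps we shall apply Lemma \ref{lmain} only to small balls. The passage from local to global convexity is then a variant of the classical argument of Tietze and Nakajima.

\begin{lem}\label{lglobal}
Let $M$ be a connected Riemannian $n$-manifold and $0<\epsilon<1$. Assume that, for every $p$ outside a compact set, the metric ball $B(p,\epsilon)$ is isometric, as a Riemannian manifold, to a convex open subset of a ball of radius $\epsilon$ in $\R^n$ or $\S^n$. Then the completion $\overline M$ is a topological manifold with boundary $\overline M\setminus M$, its closed bounded subsets are compact, and any two points of $M$ are joined by a minimizing geodesic in $M$.
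\end{lem}

\begin{proof}
A path of length less than $\epsilon$ between points of $B(p,\epsilon/2)$ stays in $B(p,\epsilon)$. So the distance of $M$ agrees on $B(p,\epsilon/2)$ with that of the model space. Therefore each point of $\overline M\setminus M$ has a neighborhood isometric to a relatively open part of a convex body, with $M$ corresponding to the interior of the body.

Thus $\overline M$ is a manifold with boundary and a complete, locally compact length space. By the Hopf--Rinow theorem \cite[I.3.7]{BH}, its closed bounded subsets are compact and shortest paths exist. A shortest path between points of $M$ cannot have a first point in $\overline M\setminus M$. Near such a point it would be a geodesic of the model space which reaches the boundary of a convex body from the interior, and such a geodesic leaves the body.
\end{proof}

The hypothesis will be checked as follows. Let $F$ be a map into $\R^n$ or $\S^n$, and let $U$ be the component through $p$ of the preimage of the $\epsilon$-ball about $F(p)$. If $F$ is a Riemannian isometry of $U$ onto a convex set, then $U=B(p,\epsilon)$. Indeed, a path from $p$ shorter than $\epsilon$ cannot leave $U$, and by convexity every point of $U$ is reached by such a path.

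\section{Efimov's theorem in arbitrary dimension}

From now on $\psi:\Sigma\to\R^{n+1}$ is a ${\cal C}^\infty$-immersion of a connected $n$-manifold without boundary, $n\geq2$. Passing to a double cover if necessary, we take $\Sigma$ oriented. We denote by $N:\Sigma\to\S^n$ the Gauss map and by $k_1,\dots,k_n$ the principal curvatures, that is, the eigenvalues of $A=dN$. The third fundamental form is $III=\langle dN,dN\rangle$.

\begin{defi}
We say that $\psi$ {\sl has gap $c>0$} at a point if no principal curvature vanishes there and
$$k_ik_j\leq-c\qquad\text{whenever }k_ik_j<0.$$
We say that $\psi$ is {\sl admissible} if it is complete and there is a compact set $C\subset\Sigma$ such that, for each $\Lambda$, all the $|k_i|$ are bounded away from zero on $\{p\in\Sigma\setminus C:|\psi(p)|\leq\Lambda\}$.
\end{defi}

\begin{remark}
A proper immersion whose principal curvatures do not vanish outside a compact set is admissible. For a negatively curved surface, having gap $c$ means $K\leq-c$.
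\end{remark}

This section is devoted to the following three theorems.

\begin{teo}\label{tfinite}
Let $\psi$ be admissible, with gap $c/(1+|\psi|)^2$ outside a compact set for some constant $c>0$. Then $\psi$ is proper, $\Sigma$ is homeomorphic to the interior of a compact manifold with boundary, and
$$\int_\Sigma|k_1\cdots k_n|\,dV<\infty.$$
\end{teo}

\begin{teo}\label{tconvex}
Let $\psi$ be admissible, with a constant gap $c>0$ on all of $\Sigma$. Then all its principal curvatures have the same sign.
\end{teo}

\begin{teo}\label{tends}
Let $n\geq3$ and let $\psi$ be admissible. Assume that, outside a compact set, $\psi$ has a constant gap $c>0$ and principal curvatures of both signs. Then $\Sigma$ has finitely many ends. Each of them is diffeomorphic to $\S^{n-1}\times[0,\infty)$ and asymptotic to a half-line. Moreover, on each end $n-1$ principal curvatures have the same sign, and the Ricci tensor has a positive eigenvalue along a divergent sequence of points.
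\end{teo}

Such ends exist in every dimension. An example is the rotation hypersurface $\{(x,s)\in\R^n\times\R:|x|=e^{-s},\ s\geq0\}$.

\subsection{Local convexity of the Gauss image}

The gap condition enters through a fact of linear algebra.

\begin{lem}\label{lalg}
Let $R$ be a symmetric $m\times m$ matrix whose eigenvalues satisfy $r_ir_j\geq-\kappa^2$, where $\kappa>0$. Then $I+SR$ is invertible for every $S\in\mathfrak{so}(m)$ with $\kappa|S|<1$.
\end{lem}

\begin{proof}
There are $\alpha,\beta\geq0$ with $-\beta I\leq R\leq\alpha I$ and $\alpha\beta\leq\kappa^2$. Hence $R^2\leq(\alpha-\beta)R+\kappa^2I$. If $w=-SRw$, then $\langle Rw,w\rangle=0$ because $S$ is skew-symmetric. So $|Rw|\leq\kappa|w|$ and $|w|\leq\kappa|S||w|$, which gives $w=0$.
\end{proof}

Assume now the hypotheses of Theorem \ref{tfinite}. Fix a compact set $C$ such that the gap condition and the bounds in the definition of admissibility hold on a neighborhood of the closure of $\Sigma\setminus C$. If the gap condition holds everywhere, we take $C=\emptyset$. We write $D(\xi,\rho)$ for the open ball of $\S^n$ with center $\xi$ and radius $\rho$.

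\begin{lem}\label{llocal}
There is $\epsilon\in(0,1)$ with the following property. For every $p$ outside a compact set, the component $U_p$ of $N^{-1}(D(N(p),\epsilon))$ through $p$ is disjoint from $C$, and $N$ maps it diffeomorphically onto a convex set.
\end{lem}

\begin{proof}
The map $N$ is a local diffeomorphism near the compact set $\partial C$. So there are $\rho\in(0,1/2)$ and a compact set $C_1\supset C$ such that every connected set which meets $\partial C$, and whose Gauss image has diameter at most $2\rho$, lies in $C_1$. For $p\notin C_1$, the component $V$ of $N^{-1}(D(N(p),\rho))$ through $p$ is therefore disjoint from $C$.

On $M=V\times(0,\infty)$, with the product metric, consider
$$f(q,\lambda)=\lambda N(q),\qquad g(q,\lambda)=\psi(q).$$
Then $df(v,\tau)=\lambda Av+\tau N$ and $dg=R\circ df$, where $R$ is the symmetric endomorphism of $\R^{n+1}$ given by
\begin{equation}\label{defR}
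R=(\lambda A)^{-1}\ \text{ on }N^\perp,\qquad RN=0.
\end{equation}
Fix $r>0$ with $9r<\sin\rho$ and $32r<\sqrt c$, and let $B\subset\R^{n+1}$ be the ball of center $N(p)$ and radius $r$. We check the hypotheses of Lemma \ref{lmain} for $\Lambda\geq1$.

On $M_\Lambda$ we have $1/2\leq\lambda\leq3/2$, and $N$ stays in a compact subset of $D(N(p),\rho)$. So (i) follows from the completeness of $\Sigma$.

On $M_\Lambda$ the matrices $R$ satisfy the hypothesis of Lemma \ref{lalg} with $\kappa=4\Lambda/\sqrt c$, and they are bounded by admissibility. For $|S|\leq8r/\Lambda$ we have $\kappa|S|\leq32r/\sqrt c<1$. Thus $(R,S)$ stays in a compact set on which $I+SR$ is invertible, and the inverses are bounded. Since $df+S\,dg=(I+SR)\,df$ and $|v|+|\tau|\leq(\|R\|+1)|df(v,\tau)|$, condition (ii) holds.

Let $\epsilon=\arcsin r$. The component of $f^{-1}(B)$ through $(p,1)$ is $\{(q,\lambda):q\in U_p,\ \lambda N(q)\in B\}$. By Lemma \ref{lmain}, $f$ is injective on it and has convex image. Hence $N$ is injective on $U_p$, and $N(U_p)$ is convex, being the radial projection of a convex subset of $B$.
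\end{proof}

Let $\gamma$ be a Riemannian metric on $\Sigma$ which equals $III$ outside $C$, and let $\overline\Sigma$ be the completion of $(\Sigma,\gamma)$. By Lemma \ref{llocal} we can apply Lemma \ref{lglobal} to $(\Sigma,\gamma)$. Outside $C$ the metric $\gamma$ has constant curvature $1$, so a minimizing geodesic contains no arc in $\Sigma\setminus C$ longer than $\pi$. Hence $\gamma$ has finite diameter, and
\begin{equation}\label{compact}
\overline\Sigma\ \text{ is a compact manifold with boundary }\ \partial\overline\Sigma=\overline\Sigma\setminus\Sigma.
\end{equation}

\subsection{Convex domains and their support functions}

By a {\sl convex domain} we mean a nonempty open set $\Omega\subset\S^n$ whose cone $\widehat\Omega=\{\lambda\xi:\lambda>0,\ \xi\in\Omega\}$ is convex. Since $0\notin\widehat\Omega$, such a set lies in an open hemisphere.

We shall use two known results.
\begin{itemize}
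\item {\sc Greene and Wu} \cite{GW}. A continuous strictly concave function on a Riemannian manifold can be approximated, within any positive continuous error, by a smooth function with negative definite Hessian. Here strictly concave means that, locally, the function stays concave after adding any sufficiently ${\cal C}^2$-small smooth function.
\item {\sc do Carmo and Warner} \cite{CW}. For $n\geq3$, a compact connected orientable hypersurface immersed in $\S^n$ with definite second fundamental form is embedded, is diffeomorphic to $\S^{n-1}$, and bounds a convex body in an open hemisphere.
\end{itemize}

\begin{lem}\label{lshape}
Assume the hypotheses of Theorem \ref{tfinite}, with $\Sigma$ noncompact.
\begin{itemize}
\item[(a)] If $C=\emptyset$, then $N$ is a diffeomorphism of $\Sigma$ onto a convex domain $\Omega$.
\item[(b)] If $n\geq3$, then $\Sigma$ has finitely many ends. Each has a closed neighborhood $E\cong\S^{n-1}\times[0,\infty)$ which $N$ maps diffeomorphically onto $\Omega\setminus{\rm Int}(\Omega')$, where $\Omega$ is a convex domain and $\Omega'\subset\Omega$ is a compact convex body.
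\end{itemize}
\end{lem}

\begin{proof}
(a) Any two points are joined by a minimizing geodesic of $III$, of length at most $\pi$. So $N$ preserves distances, and any two points of the open set $\Omega=N(\Sigma)$ are joined in $\Omega$ by a minimizing arc. If $\Omega$ contained antipodal points $\pm\xi$, the arcs from $\xi$ to the points near $-\xi$ would give $\Omega=\S^n$, and $\Sigma$ would be compact. Hence $\widehat\Omega$ is convex.

(b) Let $d$ be the distance to $\partial\overline\Sigma$ and put $u=\sin d$ on $\{0<d<d_0\}$, with $d_0$ small. Near a point $p$ of this set, $d$ is the spherical distance from $N$ to the boundary of the convex set $N(U_p)$. So $u=\inf_\nu\langle N,\nu\rangle$ near $p$, where $\nu$ runs over the poles of the hemispheres containing $N(U_p)$. Each function $\langle N,\nu\rangle$ has Hessian $-\langle N,\nu\rangle\gamma\leq-u\gamma$. Hence $u$ is strictly concave, and there is a smooth function $\tilde u$ with negative definite Hessian and $u/2<\tilde u<2u$.

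All points of $\Sigma$ near a given point of $\partial\overline\Sigma$ are joined, by geodesics in $\{0<d<d_0\}$, to a fixed point where $\tilde u$ is larger. By concavity they are not critical points of $\tilde u$. By \eqref{compact}, the map $\tilde u:\{\tilde u\leq t_0\}\to(0,t_0]$ is then a proper submersion for small $t_0$. Its domain has relatively compact complement and finitely many components $E\cong\Gamma\times(0,t_0]$, one for each end.

Each level $E\cap\{\tilde u=t\}$ is immersed by $N$ in $\S^n$ with definite second fundamental form. It is therefore an embedded sphere bounding a convex body $\Omega_t$, which lies on the side where $\tilde u$ increases. As $t$ decreases these spheres move strictly outwards. So the bodies $\Omega_t$ are strictly nested, and the spheres sweep out the region between them exactly once. We take $\Omega=\bigcup_t\Omega_t$ and $\Omega'=\Omega_{t_0}$.
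\end{proof}

The next lemma describes the position vector near $\partial\Omega$. Its proof is a second application of Lemma \ref{lmain}.

\begin{lem}\label{lsupport}
Let $\Omega\subset\S^n$ be a convex domain, $h$ a smooth $1$-homogeneous function on $\widehat\Omega$, and $X=\nabla h$. Assume that $|X(\xi)|\to\infty$ as $\xi\in\Omega$ tends to $\partial\Omega$, and that at the points of $\Omega$ the eigenvalues of $dX$ satisfy $r_ir_j\geq-\kappa^2$ for a constant $\kappa>0$.
\begin{itemize}
\item[(a)] Let $e$ be a unit vector, $P=\{\xi:\langle\xi,e\rangle=1\}$, and let $\pi_e$ be the orthogonal projection onto $e^\perp$. If $\xi,\xi'\in\widehat\Omega\cap P$ and $\langle X(\xi)-X(\xi'),\xi-\xi'\rangle=0$, then
$$|\pi_e(X(\xi)-X(\xi'))|\leq4\kappa|\xi-\xi'|.$$
\item[(b)] Let $L\subset\S^n$ be the compact set of limit values of $X/|X|$ at $\partial\Omega$. Then $\langle\nu,\xi\rangle$ is either positive for all $(\nu,\xi)\in L\times\Omega$, or negative for all of them.
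\end{itemize}
\end{lem}

\begin{proof}
(a) Suppose the inequality fails, so that $\xi\neq\xi'$. Apply \eqref{skew} to $y=\pi_e(X(\xi)-X(\xi'))$ and $w=\xi'-\xi$. We obtain $S_0\in\mathfrak{so}(n+1)$ with $S_0y=w$, $S_0e=0$ and $|S_0|<1/(4\kappa)$. The map
$$f:\widehat\Omega\to\R^{n+1},\qquad f(\zeta)=\zeta+S_0X(\zeta),$$
satisfies $f(\xi)=f(\xi')$ and $\langle f(\zeta),e\rangle=\langle\zeta,e\rangle$.

Take $g=X$, and let $B$ be any ball of radius $1/18$ centered on $P$. On $M_\Lambda$ the point $\zeta$ is bounded, $|\zeta|\geq\langle\zeta,e\rangle\geq1/2$, and $\zeta/|\zeta|$ stays away from $\partial\Omega$. So $M_\Lambda$ is compact. By homogeneity, the eigenvalues of $dX$ satisfy $r_ir_j\geq-(2\kappa)^2$ there. By Lemma \ref{lalg}, $df+S\,dg=I+(S_0+S)dX$ is invertible on $M_\Lambda$ for $|S|\leq1/(4\kappa)$. Thus Lemma \ref{lmain} applies.

Intersecting with $P$, we see that the local diffeomorphism $f:\widehat\Omega\cap P\to P$ maps each component of the preimage of $B\cap P$ diffeomorphically onto a convex set. Give the connected manifold $\widehat\Omega\cap P$ the flat metric induced by $f$. By Lemma \ref{lglobal}, $\xi$ and $\xi'$ are joined by a geodesic. Its image under $f$ is a nontrivial segment, which contradicts $f(\xi)=f(\xi')$.

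(b) Suppose that $\langle\nu,a\rangle=0$ for some $\nu\in L$ and $a\in\Omega$. Take $\xi_k\to\xi_\infty\in\partial\Omega$ such that $X_k=X(\xi_k)$ satisfies $X_k/|X_k|\to\nu$. Since $\xi_\infty\neq\pm a$ and $n\geq2$, there is a unit vector $e\perp a$ with $\langle e,\xi_\infty\rangle>0$ and $e\neq\pm\nu$. Rescale $\xi_k$ and $\xi_\infty$ so that they lie in $P$. Then $\xi_\infty+a\in\widehat\Omega\cap P$.

On a small closed ball of $\widehat\Omega\cap P$ about $\xi_\infty+a$, the functions
$$\xi'\mapsto\frac{\langle X_k-X(\xi'),\xi_k-\xi'\rangle}{|X_k|}$$
converge uniformly to $\langle\nu,\xi_\infty-\xi'\rangle$. This is a nonconstant affine function on $P$ which vanishes at the center of the ball. So the functions have a zero in the ball for large $k$. By (a), $\pi_e(X_k)$ is bounded, which is impossible because $\pi_e(\nu)\neq0$.

Hence $\langle\nu,\xi\rangle\neq0$ on $L\times\Omega$, and its sign does not depend on $\xi$. For fixed $a\in\Omega$ it follows that $\langle X,a\rangle\neq0$ outside a compact subset of $\Omega$. As $\Omega\cong\R^n$ has only one end, the sign does not depend on $\nu$ either.
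\end{proof}

\subsection{Proof of Theorems \ref{tfinite}, \ref{tconvex} and \ref{tends}}

\begin{proof}[Proof of Theorem \ref{tfinite}]
The topological statement is \eqref{compact}. By compactness, $\Sigma$ is covered by a compact set and finitely many of the sets $U_p$. So $\gamma$ has finite volume, and outside $C$ its volume element is $|k_1\cdots k_n|\,dV$.

Suppose that $\psi$ is bounded on a divergent sequence $p_k$. Consider the closed unit balls about the $p_k$ in the induced metric. They are compact, they miss $C$ for large $k$, and $\psi$ is bounded on their union. By admissibility, $III\geq\beta^2\langle d\psi,d\psi\rangle$ on them for some $\beta>0$. So the $\gamma$-distance from $p_k$ to $\partial\overline\Sigma$ is at least $\beta$. By \eqref{compact} a subsequence converges in $\Sigma$, a contradiction. Hence $\psi$ is proper.
\end{proof}

Suppose now that the gap is constant, and that we are in one of the two cases of Lemma \ref{lshape}. In case (a) put $E=\Sigma$. Extend $X=\psi\circ(N|_E)^{-1}$ as a $0$-homogeneous map. It is the gradient of the support function $h(\xi)=\langle X(\xi),\xi\rangle$, and $dX$ is the endomorphism \eqref{defR}. Since $\psi$ is proper, $|X|\to\infty$ at $\partial\Omega$.

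In case (b) we multiply $h$ by a $0$-homogeneous cutoff which vanishes near $\Omega'$ and equals $1$ outside a compact subset of $\Omega$. This defines $h$ and $X=\nabla h$ on all of $\widehat\Omega$, and changes nothing near $\partial\Omega$. In both cases the hypotheses of Lemma \ref{lsupport} hold for some $\kappa$, and $L$ is the set of limit values of $\psi/|\psi|$ on $E$. After replacing $N$ by $-N$ if necessary,
\begin{equation}\label{positive}
\langle\nu,\xi\rangle>0\qquad\text{for all }\nu\in L,\ \xi\in\Omega.
\end{equation}

\begin{proof}[Proof of Theorem \ref{tconvex}]
Some height function $\langle\psi,a\rangle$, $a\neq0$, attains its minimum. This is clear if $\Sigma$ is compact. Otherwise take $a\in\Omega$; by \eqref{positive}, $\langle\psi,a\rangle$ tends to $+\infty$ at infinity. At a minimum point $A$ is semidefinite. Since $A$ is everywhere invertible and $\Sigma$ is connected, $A$ is definite everywhere.
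\end{proof}

\begin{proof}[Proof of Theorem \ref{tends}]
The number and the topology of the ends are given by Lemma \ref{lshape}. Fix an end $E$, small enough for the hypotheses to hold on it. No nonzero height function has a local extremum in the interior of $E$. As in \cite{GMT}, we exploit the resulting convex hull property of the cross sections.

Let $a$ be a vector such that $\langle a,\cdot\rangle>0$ on $L$, and put $s=\langle\psi,a\rangle$. Near infinity $s$ is comparable to $|\psi|$. For large $t$, the set $\Gamma_t=E\cap\{s=t\}$ is therefore compact, nonempty and disjoint from $\partial E$. For $\theta\in\R^{n+1}$ define
$$\varphi_\theta(t)=\max_{\Gamma_t}\,\langle\psi,\theta\rangle.$$
On $\{t_1\leq s\leq t_2\}$ every function $\langle\psi,\theta\rangle+\alpha s$, $\alpha\in\R$, attains its maximum on $\Gamma_{t_1}\cup\Gamma_{t_2}$. Hence $\varphi_\theta$ is convex. Where it is differentiable we write $\alpha_\theta(t)=-\varphi_\theta'(t)$. The function $\langle\psi,\theta\rangle-\varphi_\theta\circ s$ is nonpositive, and it vanishes where the maximum is attained. Therefore
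\begin{equation}\label{normal}
\theta+\alpha_\theta(t)\,a\ \text{ is normal to $E$ at the maximum points of $\langle\psi,\theta\rangle$ on $\Gamma_t$.}
\end{equation}

\noindent{\sc Step I: $L$ is a single point.} Suppose that $\nu_1,\nu_2\in L$ are distinct. They are linearly independent by \eqref{positive}. Take a vector $b$ with $\langle b,\nu_2\rangle<0<\langle b,\nu_1\rangle$, and put
$$\theta=b-\Big(\max_{\nu\in L}\frac{\langle b,\nu\rangle}{\langle a,\nu\rangle}\Big)a.$$
Then $\langle\theta,\cdot\rangle$ is nonpositive on $L$, vanishes at some $\nu_0\in L$, and is negative at $\nu_2$. It follows that $\limsup_{t\to\infty}\varphi_\theta(t)/t=0$. By convexity, $\alpha_\theta(t)\geq0$ and $\alpha_\theta(t)\to0$. For large $t$, the normal vector in \eqref{normal} has nonnegative product with $\nu_0$ and negative product with $\nu_2$. This contradicts \eqref{positive}.

\medskip
\noindent{\sc Step II: The cross sections converge.} Write $L=\{\nu\}$. From now on take $a=\nu$, and write $\psi=x+s\nu$ with $x\perp\nu$. Then $|x|=o(s)$. For a unit vector $\theta\perp\nu$, the convex function $\varphi_\theta$ is $o(t)$, hence nonincreasing. So the convex hulls of the sets $x(\Gamma_t)$ decrease to a nonempty compact convex set $K\subset\nu^\perp$. In particular $x$ is bounded. As $\varphi_\theta$ is convex and bounded,
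\begin{equation}\label{limits}
\varphi_\theta(t)\to\max_K\,\langle\cdot,\theta\rangle,\qquad t\,\alpha_\theta(t)\to0\qquad(t\to\infty).
\end{equation}

Since $\langle N,\nu\rangle>0$, \eqref{normal} shows that $\alpha_\theta(t)>0$ and that $\theta+\alpha_\theta(t)\nu$ is a positive multiple of $N$. Hence $\theta\in\partial\Omega$, and by convexity $\theta+\alpha\nu\in\widehat\Omega$ for all small $\alpha>0$. Write
$$X(\theta+\alpha\nu)=x_\alpha+s_\alpha\nu,\qquad x_\alpha\perp\nu.$$
Then $s_\alpha\to\infty$ as $\alpha\to0$. For $\alpha=\alpha_\theta(t)$ and large $t$, we have $s_\alpha=t$ and $\langle x_\alpha,\theta\rangle=\varphi_\theta(t)$. The function $\alpha\mapsto h(\theta+\alpha\nu)$ has derivative $s_\alpha$, so it is monotone near $0$. Computing its limit along $\alpha=\alpha_\theta(t)$ by \eqref{limits}, we get
\begin{equation}\label{hlimit}
h(\theta+\alpha\nu)=\langle x_\alpha,\theta\rangle+\alpha s_\alpha\to\max_K\,\langle\cdot,\theta\rangle\qquad(\alpha\to0).
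\end{equation}

\noindent{\sc Step III: $K$ is a single point.} Otherwise, choose a unit vector $\theta\perp\nu$ such that $\langle\cdot,\theta\rangle$ is not constant on $K$. If $\theta'\perp\nu$ is a unit vector close to $-\theta$ but different from it, no point of $K$ maximizes both $\langle\cdot,\theta\rangle$ and $\langle\cdot,\theta'\rangle$.

Let $t$ be large, with $\varphi_\theta$ and $\varphi_{\theta'}$ differentiable at $t$. Put $\alpha'=\alpha_{\theta'}(t)$ and $\xi'=\theta'+\alpha'\nu$. Then $X(\xi')=x'+t\nu$ with $x'\perp\nu$ and $\langle x',\theta'\rangle=\varphi_{\theta'}(t)$. For $\xi=\theta+\alpha\nu$ we have
\begin{equation}\label{product}
\langle X(\xi)-X(\xi'),\xi-\xi'\rangle=\langle x_\alpha-x',\theta-\theta'\rangle+(s_\alpha-t)(\alpha-\alpha').
\end{equation}
This is nonnegative at $\alpha=\alpha_\theta(t)$ and tends to $-\infty$ as $\alpha\to0$. Choose $\alpha\in(0,\alpha_\theta(t)]$ at which it vanishes.

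The vector $e=(\theta+\theta')/|\theta+\theta'|$ is orthogonal to $\nu$, and $\langle\xi,e\rangle=\langle\xi',e\rangle=|\theta+\theta'|/2$. After dividing $\xi$ and $\xi'$ by this constant, Lemma \ref{lsupport}(a) shows that $|s_\alpha-t|$ is bounded independently of $t$. Hence $\alpha s_\alpha\to0$ as $t\to\infty$, by \eqref{limits}.

Along a sequence $t\to\infty$, the points $x_\alpha$ and $x'$ converge to points $y,y'\in K$. By \eqref{hlimit} and \eqref{limits}, $y$ maximizes $\langle\cdot,\theta\rangle$ and $y'$ maximizes $\langle\cdot,\theta'\rangle$ on $K$. Passing to the limit in \eqref{product} gives
$$\langle y-y',\theta\rangle+\langle y'-y,\theta'\rangle=0.$$
Both terms are nonnegative, so both vanish and $y$ maximizes both functions, a contradiction. Thus $K=\{x_0\}$, and $E$ is asymptotic to the half-line $\{x_0+s\nu:s\geq0\}$.

\medskip
\noindent{\sc Step IV: The signs of the curvatures.} For large $t$, consider on $E$ the function $|x|^2-\frac12(s-t)^2$. It is nonnegative on $\Gamma_t$, and $x$ is bounded. So it attains its maximum at an interior point $p_t$, with $|s(p_t)-t|$ bounded. Let $\mu$ be the $N$-component of its gradient in $\R^{n+1}$ at that point. The Hessian at $p_t$ is nonpositive, which means that
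$$\mu\langle Av,v\rangle\geq2|v|^2-3\langle v,\nu\rangle^2\qquad\text{for all tangent vectors }v.$$
By the min-max principle, the principal curvatures at $p_t$ can be numbered so that
$$\mu k_1,\dots,\mu k_{n-1}\geq2,\qquad\mu k_n\geq-1.$$
So $n-1$ of them have the same sign at $p_t$, and hence on all of $E$. By the Gauss equation, $k_1(k_2+\dots+k_n)$ is an eigenvalue of the Ricci tensor. Since $n\geq3$,
$$\mu^2k_1(k_2+\dots+k_n)\geq2\big(2(n-2)-1\big)>0.\qedhere$$
\end{proof}

\section{Complete hypersurfaces with negative Ricci curvature}

We now apply the preceding theorems to the question of Reilly and Yau. We write $H=k_1+\dots+k_n$.

\begin{teo}\label{tric}
Let $\psi:\Sigma\to\R^{n+1}$, $n\geq2$, be a complete immersed hypersurface such that $H$ is bounded on $\{|\psi|\leq\Lambda\}$ for each $\Lambda$. Let $c>0$.
\begin{itemize}
\item[(a)] The inequality ${\rm Ric}\leq-c$ cannot hold on all of $\Sigma$.
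\item[(b)] If $n\geq3$ and ${\rm Ric}\leq-c$ outside a compact set, then $\Sigma$ is compact.
\end{itemize}
\end{teo}

\begin{proof}
The eigenvalues of the Ricci tensor are $k_i(H-k_i)$. At a point where ${\rm Ric}\leq-c$, the principal curvatures therefore take both signs and satisfy
$$k_i^2-Hk_i-c\geq0.$$
The roots $\mu_-<0<\mu_+$ of $k^2-Hk-c$ have product $-c$, and no $k_i$ lies between them. So $\psi$ has gap $c$ at that point. The same inequality gives
$$|k_i|\geq\frac{c}{|H|+\sqrt c},$$
so in both cases $\psi$ is admissible. Now (a) follows from Theorem \ref{tconvex}. In case (b), the last assertion of Theorem \ref{tends} shows that $\Sigma$ has no ends.
\end{proof}

A proper immersion is complete and its sets $\{|\psi|\leq\Lambda\}$ are compact. Hence we have:

\begin{cor}\label{cproper}
No properly immersed hypersurface of $\R^{n+1}$, $n\geq2$, has Ricci curvature bounded above by a negative constant. If $n\geq3$ and the hypersurface is not compact, no such bound holds outside a compact set.
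\end{cor}

\begin{remark}
The restriction $n\geq3$ is needed, as the cusps described in \cite{GMT} show. Also, the bound ${\rm Ric}\leq-c$ cannot be relaxed to ${\rm Ric}<0$, since the $n$-dimensional catenoid is properly embedded and has negative Ricci curvature.
\end{remark}

\begin{remark}\label{rsx}
Suppose that ${\rm Ric}<0$ and that there are at least two principal curvatures of each sign. At a given point, orient so that $H\geq0$. Every positive principal curvature exceeds $H$, so some negative one is less than $-H/n$. There are then sectional curvatures greater than $H^2$ and less than $-H^2/n$. If the sectional curvature omits a real value, as in \cite{SX}, it is bounded on one side, and so $H$ is bounded on all of $\Sigma$. Theorem \ref{tric} allows $H$ to grow arbitrarily fast as $|\psi|\to\infty$.
\end{remark}

\end{document}
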